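\documentclass[reqno,a4paper]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[left=3cm,right=3cm,top=3cm,bottom=3cm]{geometry}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{theoremA}{Theorem}
\renewcommand{\thetheoremA}{\Alph{theoremA}}
\newtheorem{corollaryA}[theoremA]{Corollary}
\newtheorem{propositionA}[theoremA]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\renewcommand{\P}{\mathbb{P}}
\renewcommand{\O}{\mathcal{O}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\Ga}{\mathbb{G}_a}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\E}{\mathcal{E}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\aalpha}{\boldsymbol{\alpha}}
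\newcommand{\muu}{\boldsymbol{\mu}}
\newcommand{\perf}{\mathrm{perf}}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Spec}{Spec}

\title{Rationally connected varieties with nowhere vanishing vector fields}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Rationally connected varieties, vector fields, positive characteristic, finite group schemes, rational points}
\subjclass[2020]{Primary: 14M22, 14L30. Secondary: 14G05, 14G17, 14L15}

\begin{document}

\begin{abstract}
We give a criterion for the quotient of a smooth projective variety by a finite group to acquire a free action of $\aalpha_p$ after a purely inseparable modification. It produces, in every characteristic $p>0$, smooth projective rationally connected varieties with a nowhere vanishing vector field. More generally, we show that a finite unipotent group scheme acts freely on such a variety if and only if it is connected. Our examples have separably rationally connected purely inseparable covers. We deduce that the Graber--Harris--Starr theorem fails for smooth projective varieties with this property, and that the Frobenius base change needed to obtain a section can be arbitrarily high. Finally, in odd characteristic, we prove that three is the least dimension of a smooth projective rationally chain connected variety with a nowhere vanishing vector field.
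\end{abstract}

\maketitle

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

This article is concerned with two related questions on smooth projective rationally connected varieties. Does every vector field on such a variety have a zero? Over the function field of a curve, can the obstruction to a rational point be purely inseparable?

\medskip

We begin with the classical picture. In characteristic zero, a smooth projective rationally connected variety has trivial Albanese variety. Its connected automorphism group is therefore linear, and every vector field vanishes somewhere by Borel's fixed point theorem. Graber, Harris and Starr \cite{GHS} proved that such a variety over the function field of a complex curve has a rational point. De Jong and Starr \cite{dJS} extended this to \emph{separably} rationally connected varieties in any characteristic.

\medskip

It is well known that separability cannot simply be dropped. Let $k$ be algebraically closed of characteristic $p$, and let $q\geq 3$ be a power of $p$. The smooth surface
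\[
x_0^{q+1}+tx_1^{q+1}+t^2x_2^{q+1}+t^3x_3^{q+1}=0
\]
over $k((t))$ is a form of a Fermat surface, which is unirational by \cite{Shi74}. It has no rational point, since its nonzero terms would have distinct valuations modulo $q+1$. Observe that this obstruction is tame: it survives every purely inseparable extension of $k((t))$.

\medskip

Between the two notions of rational connectedness lie the varieties that become separably rationally connected after a purely inseparable cover. They appear in the work of Shen \cite{Shen}, who shows that a freely rationally connected variety has a finite purely inseparable morphism to a separably rationally connected one. He deduces that a family over a curve with normal, freely rationally connected geometric generic fiber has a section after a Frobenius base change. Waldron and Witaszek \cite{WW} recently found a smooth Fano fourfold which is not separably uniruled, so \cite{dJS} does not cover all smooth Fano varieties either.

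\subsection{Rational connectedness up to Frobenius}

Throughout, $k$ is an algebraically closed field of characteristic $p>0$. Schemes and morphisms are over $k$ unless another base is named, and varieties are integral. We write $F^{\perf}$ for the perfect closure of a field $F$.

\medskip

We call a variety $X$ \emph{separably rationally connected up to Frobenius} if there is an isomorphism of $k$-algebras
\begin{equation}\tag{$\star$}\label{eq:star}
k(X)^{\perf}\cong k(W)^{\perf}
\end{equation}
for some separably rationally connected variety $W$. Such an $X$ is rationally connected (Lemma \ref{lem:frobenius}).

\medskip

The two opening questions are linked by free actions of infinitesimal group schemes. A free action of $\aalpha_p$ on $X$ is a nowhere vanishing vector field $\xi$ with $\xi^p=0$. If $X$ is projective, it also gives a form of $X$ over $k((t))$ without points, which is split by $k((t^{1/p}))$. The difficulty is to make $X$ smooth. Every finite group scheme is the fundamental group scheme of a smooth projective variety by \cite[Theorem 4.3]{Bassan}, but the total space of an infinitesimal torsor over a smooth variety is usually singular.

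\subsection{The main results}

Our first result determines which unipotent group schemes can act freely.

\begin{theoremA}\label{thm:A}
Let $G$ be a finite unipotent group scheme, not necessarily commutative. The following are equivalent:
\begin{enumerate}
\item $G$ is connected.
\item $G$ acts freely on a smooth projective variety which is separably rationally connected up to Frobenius.
\item $G$ acts freely on a smooth projective rationally chain connected variety.
\end{enumerate}
\end{theoremA}

The new implication is $(1)\Rightarrow(2)$. We know of no earlier example satisfying (3), even for $G=\aalpha_p$. The words ``up to Frobenius'' cannot be removed (Remark \ref{rem:sharp}). In particular, the first question has a negative answer in every positive characteristic:

\begin{corollaryA}\label{cor:B}
For every $r\geq1$, there are smooth projective rationally connected varieties $X$ and $Y$ such that:
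\begin{enumerate}
\item $X$ has $r$ global vector fields which are linearly independent at every point;
\item $Y$ has $r$ global one-forms which are linearly independent at every point.
\end{enumerate}
\end{corollaryA}

Next, we twist the varieties of Theorem \ref{thm:A} by torsors. Recall that the \emph{index} of a variety over a field is the greatest common divisor of the degrees of its closed points.

\begin{theoremA}\label{thm:C}
Let $K$ be $k((t))$ or the function field of a curve over $k$, and let $m\geq1$. There is a smooth projective variety $Y$ over $K$ with the following properties:
\begin{enumerate}
\item Over $K^{1/p^m}$, it is isomorphic to the base change of a $k$-variety which is separably rationally connected up to Frobenius. In particular, it has a point over $K^{1/p^m}$.
\item The index of $Y$ is $p^m$. In particular, it has no point over $K^{1/p^{m-1}}$.
\end{enumerate}
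\end{theoremA}

Thus the second question has a positive answer. The theorem of de Jong and Starr does not extend to smooth projective varieties that satisfy \eqref{eq:star} geometrically, and no fixed power of Frobenius repairs it.

\medskip

The varieties above have large dimension. In odd characteristic there are small explicit examples.

\begin{propositionA}\label{prop:D}
A smooth projective rationally chain connected variety of dimension at most two has no nowhere vanishing vector field. If $p\geq3$, then $\aalpha_p$ acts freely on:
\begin{enumerate}
\item a smooth projective rationally chain connected threefold;
\item a smooth projective rationally connected fourfold.
\end{enumerate}
\end{propositionA}

We do not settle whether every smooth \emph{Fano} variety over $k(t)$ has a rational point. Our basic examples are fibered in abelian varieties, so they are not Fano. We also do not know whether $\muu_p$ can act freely on a smooth projective rationally connected variety.

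\medskip

The construction combines two classical ideas. The first, due to Moret-Bailly \cite{MB} (see also \cite{RS}), is to divide a constant abelian scheme by a moving infinitesimal subgroup. We do this equivariantly for a finite group $\Gamma$, so that the quotient has a $\Gamma$-invariant nowhere vanishing vector field although the original abelian variety has none. The second, due to Shioda \cite{Shi77} for Kummer surfaces, is that finite quotients of supersingular abelian varieties can be unirational. Dividing by $\Gamma$ then creates rational curves and preserves the vector field.

\subsection{Structure of the article}

Section \ref{sec:prelim} collects facts on free actions and rational connectedness, and fixes the notation.

In Section \ref{sec:criterion}, we prove the criterion (Proposition \ref{prop:criterion}) and show when its hypothesis can be met.

Section \ref{sec:construction} applies it to Jacobians of Artin--Schreier curves. We then pass from $\aalpha_p$ to all infinitesimal unipotent group schemes by contracted products, which proves Theorem \ref{thm:A} and Corollary \ref{cor:B}.

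Section \ref{sec:applications} contains the proofs of Theorem \ref{thm:C} and Proposition \ref{prop:D}.

\section{Preliminaries}\label{sec:prelim}

\subsection{Free actions and contracted products}

An action of a finite locally free group scheme is \emph{free} if the scheme-theoretic stabilizer of every geometric point is trivial. An action of $\aalpha_p$ on a variety $X$ is a derivation $\xi$ of $\O_X$ with $\xi^p=0$. It is free if and only if every closed point $x$ has a function $f\in\O_{X,x}$ with $\xi(f)$ invertible.

\begin{lemma}\label{lem:quotient}
Let $B$ be a projective variety, and let $H$ be a finite locally free $B$-group scheme acting freely on a projective $B$-scheme $Z$. Then $Z/H$ is a projective scheme and $Z\to Z/H$ is an $H$-torsor. If $Z$ is smooth over $k$, or over $B$, then so is $Z/H$.
\end{lemma}

\begin{proof}
The quotient exists and $Z\to Z/H$ is a torsor by \cite[Exp.~V, Th\'eor\`eme 4.1]{SGA3}. It is proper, and the norm of an ample line bundle is ample. Smoothness descends along the finite faithfully flat morphism $Z\to Z/H$ by \cite[Proposition 17.7.7]{EGA}.
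\end{proof}

Suppose that $H$ is commutative, that $P\to B'$ is an $H$-torsor over a $B$-scheme $B'$, and that $H$ acts on a projective $B$-scheme $T$. The \emph{contracted product} $P\times^H_BT$ is the quotient of $P\times_BT$ by the antidiagonal action. Its pullback along $P\to B'$ is $P\times_BT$. Hence it is smooth over $B'$ whenever $T$ is smooth over $B$, however singular $P$ may be.

\medskip

For a vector bundle $\E$ on $B$, viewed as a vector group, let $\aalpha_\E$ be the kernel of its relative Frobenius. Thus
\begin{equation}\label{eq:alpha}
0\longrightarrow\aalpha_\E\longrightarrow\E\longrightarrow F_B^*\E\longrightarrow0
\end{equation}
is exact in the fppf topology. The functor $\E\mapsto\aalpha_\E$ takes short exact sequences of vector bundles to short exact sequences of finite locally free group schemes. For a vector space $V$, we have $\aalpha_V\cong\aalpha_p^{\dim V}$.

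\subsection{Rational connectedness}

A variety $W$ is \emph{rationally connected} if there are a variety $M$ and a rational map $M\times\A^1\dashrightarrow W$ whose two-point map
\[
M\times\A^1\times\A^1\dashrightarrow W\times W
\]
is dominant. It is \emph{separably rationally connected} if this map can also be chosen separable. Both properties are birational and stable under products. A projective variety is \emph{rationally chain connected} if two general points are joined by a chain of rational curves. We refer to \cite[\S IV.3]{Kollar}.

\begin{lemma}\label{lem:frobenius}
A variety $X$ satisfies \eqref{eq:star} if and only if there is a dominant, generically finite and purely inseparable rational map $W\dashrightarrow X$ with $W$ separably rationally connected. Such varieties are rationally connected, and their class is stable under products.
\end{lemma}

\begin{proof}
A map as in the statement induces \eqref{eq:star}. Conversely, \eqref{eq:star} gives an inclusion $k(X)\subset k(W)^{1/p^e}$ for some $e$, since $k(X)$ is finitely generated. This extension is finite and purely inseparable. The larger field is the function field of a Frobenius twist of $W$, which is again separably rationally connected. The last assertions follow.
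\end{proof}

\begin{lemma}\label{lem:SB}
Let $\ell\neq p$ be a prime. Let $W\dashrightarrow\A^n$ be a dominant rational map whose generic fiber is birational to a Severi--Brauer variety of dimension $\ell-1$. Then $W$ is separably rationally connected.
\end{lemma}

\begin{proof}
Put $\Lambda=\A^n\times\A^n$, and consider the family of lines
\[
\Lambda\times\A^1\longrightarrow\A^n,\qquad (a,b,\tau)\longmapsto a+\tau b.
\]
The Brauer class of the generic fiber is killed by $\ell$. Its pullback vanishes over $\overline{k(\Lambda)}(\tau)$ by Tsen's theorem. As $\ell\neq p$, it already vanishes over $k(\Lambda)^{\mathrm{sep}}(\tau)$. So there is a variety $\Lambda'$, \'etale over $\Lambda$, such that the pullback of $W$ to $\Lambda'\times\A^1$ is birational over this base to $\Lambda'\times\A^1\times\A^{\ell-1}$.

Let $M=\Lambda'\times\A^{\ell-1}\times\A^{\ell-1}$. To $(\lambda,c,d)\in M$ we attach the image in $W$ of the curve $\tau\mapsto(\lambda,\tau,c+\tau d)$. For $\tau_1\neq\tau_2$, the map $(c,d)\mapsto(c+\tau_1d,c+\tau_2d)$ is a linear isomorphism. Hence the two-point map is birationally the base change to $W\times W$ of
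\[
\Lambda'\times\A^1\times\A^1\longrightarrow\A^n\times\A^n,\qquad(\lambda,\tau_1,\tau_2)\longmapsto(a+\tau_1b,\,a+\tau_2b).
\]
This morphism is smooth where $\tau_1\neq\tau_2$.
\end{proof}

\subsection{Setup}\label{sub:setup}

From now on, we put
\[
\ell=\begin{cases}2&\text{if }p\geq3,\\ 3&\text{if }p=2,\end{cases}
\qquad\Gamma=\muu_\ell\times\muu_\ell,\qquad S=\P^{\ell-1}.
\]
Let $\zeta$ be a primitive $\ell$-th root of unity. We let two generators of $\Gamma$ act on $S$ by the matrix $\mathrm{diag}(1,\zeta,\dots,\zeta^{\ell-1})$ and by the cyclic permutation of the coordinates. The commutator of these matrices is a scalar different from $1$. So this is a faithful action of $\Gamma$ without fixed points, and every stabilizer $\Gamma_s$ has order $1$ or $\ell$.

\section{A criterion for free actions on finite quotients}\label{sec:criterion}

\subsection{Admissible flags}

\begin{definition}\label{def:flag}
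Let $V$ be a finite-dimensional representation of $\Gamma$. An \emph{admissible flag} for $V$ is a pair of $\Gamma$-stable subbundles
\[
N'\subset N\subset V\otimes\O_S
\]
together with a $\Gamma$-equivariant isomorphism $N/N'\cong\O_S$.
\end{definition}

Since $|\Gamma|$ is prime to $p$, an admissible flag can exist only if $V^{\Gamma_s}\neq0$ for all $s\in S$. Up to multiplicities, this condition is sufficient. In particular, it is not necessary that $V^\Gamma\neq0$.

\begin{lemma}\label{lem:flag}
Let $V_0$ be a representation of $\Gamma$ with $V_0^{\Gamma_s}\neq0$ for all $s\in S(k)$. Then $V_0^{\oplus r}$ has an admissible flag for some $r\geq1$.
\end{lemma}

\begin{proof}
Let $\rho\colon S\to S/\Gamma$ be the quotient, and let $\mathcal V=\rho_*(V_0\otimes\O_S)^\Gamma$. Choose a very ample line bundle $L_0$ on $S/\Gamma$ such that $\mathcal V\otimes L_0$ is globally generated. Put $L=\rho^*L_0$, with its natural linearization.

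A nonzero vector of $V_0^{\Gamma_s}$ defines an invariant section of $V_0\otimes\O_S$ on the reduced orbit of $s$. Extending it to an invariant affine neighborhood and averaging, we obtain a local section of $\mathcal V$ which does not vanish at $s$. Therefore the elements of a basis of $H^0(S,V_0\otimes L)^\Gamma$ have no common zero. They define an equivariant subbundle
\[
L^{-1}\subset V_0^{\oplus a}\otimes\O_S.
\]
A basis of $H^0(S/\Gamma,L_0)$ defines an equivariant surjection $N=(L^{-1})^{\oplus b}\to\O_S$. We take for $N'$ its kernel, and $r=ab$.
\end{proof}

For odd $p$, there is a small admissible flag.

\begin{example}\label{ex:Klein}
Let $p\geq3$, so that $\Gamma\subset\mathrm{PGL}_2$ is a Klein four-group acting on $S=\P^1$. Let $V=H^0(\P^1,T_{\P^1})$. Each involution has trace $-1$ on $V$, so $V$ is the sum of the three nontrivial characters of $\Gamma$. Let $N$ be the kernel of the evaluation map $V\otimes\O_{\P^1}\to T_{\P^1}$. A vector field vanishing at $s$ acts on the cotangent line at $s$ by a scalar. This defines a $\mathrm{PGL}_2$-equivariant surjection $N\to\O_{\P^1}$. Its kernel $N'$ completes an admissible flag for $V$.
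\end{example}

\subsection{An equivariant resolution}

We need a resolution of singularities to which invariant derivations lift. We obtain it by blowing up the eigensheaves, as in the construction of Hilbert schemes of abelian group orbits \cite{Nak}.

\begin{lemma}\label{lem:resolution}
Let $\Gamma$ act faithfully and without fixed points on a smooth projective variety $Z'$, with quotient $\pi\colon Z'\to X_0$. For a character $\chi$ of $\Gamma$, let $\M_\chi\subset\pi_*\O_{Z'}$ be the corresponding eigensheaf. Then the blow-up of $X_0$ along the ideal
\[
\mathcal I=\prod_\chi\big(\M_\chi\cdot\M_{\chi^{-1}}\big)\subset\O_{X_0}
\]
is smooth.
\end{lemma}

\begin{proof}
The ideal is trivial near a free orbit. Let $z\in Z'$ have stabilizer of order $\ell$. As $\ell\neq p$, the action of this stabilizer can be linearized. So, \'etale locally at $\pi(z)$, we have $X_0=\Spec R$, where $R$ is the ring of invariants of a diagonal action of $\muu_\ell$ on a polynomial ring. The sheaf $\M_\chi$ corresponds to the module $M_i$ of polynomials of weight $i$, where $i\in\mathbb Z/\ell\mathbb Z$ is the restriction of $\chi$. Thus $\mathcal I$ is a positive power of $M_1M_{-1}$, and it suffices to blow up this last ideal. Coordinates of weight zero contribute a smooth factor, and we omit them.

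If $\ell=2$, all coordinates $x_i$ have weight one, and we blow up $(x_ix_j)_{i,j}$. The result is covered by affine spaces with coordinates $x_i^2$ and $x_j/x_i$ for $j\neq i$.

If $\ell=3$, let $x_i$ be the coordinates of weight one and $y_j$ those of weight two. Then $M_1$ is generated by the $x_i$ and the $y_jy_{j'}$, while $M_2$ is generated by the $y_j$ and the $x_ix_{i'}$. Where $y_jy_{j'}$ generates the transform of $M_1$, so does $y_j^2$, and similarly for $M_2$. Hence the blow-up is covered by the charts
\[
U(a,b)=\Spec R[a^{-1}M_1,\,b^{-1}M_2],\qquad a\in\{x_i,y_j^2\},\quad b\in\{y_j,x_i^2\}.
\]
On $U(x_i,x_{i'}^2)$ the function $x_{i'}/x_i$ is invertible, so this chart lies in $U(x_i,x_i^2)$. In the same way, $U(y_{j'}^2,y_j)\subset U(y_j^2,y_j)$. On $U(y_j^2,x_i^2)$, the regular functions $x_i/y_j^2$, $y_j/x_i^2$ and $x_iy_j$ have product $1$, so this chart lies in $U(x_i,y_j)$. After renumbering, three charts remain:
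\begin{align*}
U(x_1,x_1^2)&=\Spec k\big[x_1^3,\ (x_i/x_1)_{i\neq1},\ (y_j/x_1^2)_j\big],\\
U(y_1^2,y_1)&=\Spec k\big[y_1^3,\ (y_j/y_1)_{j\neq1},\ (x_i/y_1^2)_i\big],\\
U(x_1,y_1)&=\Spec k\big[x_1^2/y_1,\ y_1^2/x_1,\ (x_i/x_1)_{i\neq1},\ (y_j/y_1)_{j\neq1}\big].
\end{align*}
Indeed, the listed functions are regular on the chart, and every monomial in $R$, $a^{-1}M_1$ or $b^{-1}M_2$ is a product of them. All three charts are affine spaces.
\end{proof}

\subsection{The criterion}

\begin{proposition}\label{prop:criterion}
Let $V$ be a representation of $\Gamma$ with an admissible flag. Let $Z$ be a smooth projective variety with an action of $\aalpha_V\rtimes\Gamma$ for which $\aalpha_V$ acts freely. Assume that there is a $\Gamma$-equivariant and $\aalpha_V$-invariant morphism $Z\to S$. Then there is a smooth projective variety $X$ with a free action of $\aalpha_p$ such that
\[
k(X)\subset k(Z/\Gamma)
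\]
is a finite purely inseparable extension.
\end{proposition}

\begin{proof}
Let $B=Z/\aalpha_V$. We pull the flag back along the induced morphism $B\to S$, and keep the notation $N'\subset N$. Then $Z\to B$ is a torsor under $\aalpha_{V\otimes\O_B}$, which contains $\aalpha_{N'}$. By Lemma \ref{lem:quotient}, the quotient
\[
Z'=Z/\aalpha_{N'}
\]
is a smooth projective variety. It is a torsor over $B$ under $\aalpha_{(V\otimes\O_B)/N'}$. This group scheme contains $\aalpha_{N/N'}\cong\aalpha_p\times B$, so $\aalpha_p$ acts freely on $Z'$. Let $\xi$ be the corresponding derivation. Since $N'$ is $\Gamma$-stable, the action of $\Gamma$ descends to $Z'$. Since the trivialization of $N/N'$ is equivariant, $\xi$ is $\Gamma$-invariant.

The group $\Gamma$ has no fixed point on $Z'$, because it has none on $S$. It also acts faithfully on $Z'$. Otherwise the image of $Z'$ in $S$ would lie in the finite fixed locus of a nontrivial element, so it would be a single point, fixed by $\Gamma$.

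The derivation $\xi$ descends to $X_0=Z'/\Gamma$, and we claim that the resulting action of $\aalpha_p$ is free. Let $z\in Z'$ be a closed point. On an invariant affine neighborhood of $z$, choose a function $f$ such that $\xi(f)$ takes the value $1$ at every point of $\Gamma\cdot z$. This is possible because $\xi$ has no zero and we may prescribe the first-order jets of $f$ at finitely many points. Then $h=\sum_{\gamma\in\Gamma}\gamma^*f$ is a function on $X_0$, and
\[
\xi(h)(z)=\sum_{\gamma\in\Gamma}\xi(f)(\gamma z)=|\Gamma|\neq0.
\]
This proves the claim.

Let $X\to X_0$ be the blow-up of Lemma \ref{lem:resolution}, which is smooth and projective. The derivation $\xi$ preserves each $\M_\chi$, hence the ideal $\mathcal I$ and its powers. It therefore lifts to $X$. The pullbacks of the functions $h$ show that the action on $X$ is free. Finally, $Z\to Z'$ is an equivariant finite universal homeomorphism, so $Z/\Gamma\to X_0$ is finite and purely inseparable.
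\end{proof}

\section{Constructing rationally connected varieties with free actions}\label{sec:construction}

\subsection{Quotients of Jacobians of Artin--Schreier curves}

Let $C$ be the smooth projective model of
\[
x^p-x=y^\ell.
\]
It has genus $g=(p-1)(\ell-1)/2\geq1$ and a single point $\infty$ at infinity. The group $\muu_\ell$ acts on $C$ by scaling $y$, with quotient $\P^1$. Hence it acts faithfully on the Jacobian $J$ of $C$. The cover of the $y$-line has group $\mathbb Z/p\mathbb Z$ and one branch point, so $J$ has $p$-rank zero by the Deuring--Shafarevich formula \cite{Subrao}.

The next lemma is a higher-dimensional form of the unirationality of supersingular Kummer surfaces \cite{Shi77}. We need it for twists of $C$.

\begin{lemma}\label{lem:Kummer}
Let $F\supset k$ be a field, and let $d_1,\dots,d_n\in F^\times$ with $n\geq1$. Let $J_i$ be the Jacobian of the curve $C_i\colon x^p-x=d_iy^\ell$ over $F$, and let $\muu_\ell$ act diagonally on $J_1\times\dots\times J_n$. Then there is an isomorphism of $F$-algebras
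\[
F\big((J_1\times\dots\times J_n)/\muu_\ell\big)^{\perf}\cong F(t_1,\dots,t_{ng})^{\perf}.
\]
\end{lemma}

\begin{proof}
The map $D\mapsto D-g\infty$ is an equivariant birational morphism $\Sym^gC_i\to J_i$. So we may replace $\prod J_i$ by $\prod\Sym^gC_i$. The function $y$ induces a rational map
\[
\prod_{i=1}^n\Sym^gC_i\dashrightarrow Q=(\Sym^g\A^1)^n\cong\A^{ng}.
\]
The group $\Gm$ acts on $Q$ by scaling $y$. Let $\sigma$ be the first elementary symmetric function on the first factor of $Q$, which has weight one. Then $\{\sigma\neq0\}\cong\Gm\times Q_1$, where $Q_1=\{\sigma=1\}$ is an affine space. In this decomposition, $\muu_\ell$ acts only on the factor $\Gm$.

Let $F_1=F(Q_1)$. The generic point of $Q_1$ is an $n$-tuple of \'etale divisors in $\A^1_{F_1}$. Write their disjoint union as $\Spec R$, with $R=R_1\times\dots\times R_n$. Let $u\in R$ be the coordinate function, and let $d=(d_1,\dots,d_n)\in R$. A lift of the divisors $y=\sigma u$ to the curves $C_i$ is a point $x$ of the Weil restriction $\mathrm{Res}_{R/F_1}\Ga$ satisfying
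\[
x^p-x=\sigma^\ell du^\ell.
\]
Passing to the quotient by $\muu_\ell$ replaces $\sigma$ by $t=\sigma^\ell$. Thus the generic fiber of $(\prod\Sym^gC_i)/\muu_\ell\dashrightarrow Q_1$ is birational to the open subset $\{t\neq0\}$ of
\[
U=\big\{(t,x)\in\Ga\times\mathrm{Res}_{R/F_1}\Ga\ :\ x^p-x=t\,du^\ell\big\}.
\]

This equation is additive in $(t,x)$, so $U$ is a subgroup scheme of a vector group over $F_1$. The projection $t\colon U\to\Ga$ is finite \'etale. Hence $U$ is smooth of dimension one, and $\{t\neq0\}$ is dense in it. This open subset is integral, being an open subset of the generic fiber of a dominant morphism of varieties. So $U$ is a smooth connected unipotent group of dimension one. Over the perfect field $F_1^{\perf}$, it is therefore isomorphic to $\Ga$ (see \cite{Russell}). We get $F_1(U)^{\perf}\cong F_1(t')^{\perf}$ for a variable $t'$. As $F_1$ is purely transcendental over $F$, the lemma follows.
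\end{proof}

Consider the following $\ell+1$ characters of $\Gamma$:
\[
\chi_\infty(\zeta_1,\zeta_2)=\zeta_1,\qquad\chi_a(\zeta_1,\zeta_2)=\zeta_1^a\zeta_2\quad(0\leq a<\ell).
\]
Their kernels are the $\ell+1$ subgroups of $\Gamma$ of order $\ell$. We write $J_\chi$ for $J$ with $\Gamma$ acting through $\chi$. For $r\geq1$, we put
\[
A_r=J_{\chi_\infty}^r\times\prod_{a=0}^{\ell-1}J_{\chi_a}^r.
\]

\begin{proposition}\label{prop:RC}
For every $r\geq1$, the variety $(A_r\times S)/\Gamma$ is separably rationally connected up to Frobenius.
\end{proposition}

\begin{proof}
Let $F=k(J_{\chi_\infty}^r/\Gamma)$. By Lemma \ref{lem:Kummer} over $k$, the field $F^{\perf}$ is the perfect closure of a purely transcendental extension of $k$.

By Kummer theory, $k(J_{\chi_\infty}^r)=F(\delta)$, where $\delta$ has weight one for the first factor of $\Gamma$ and $d=\delta^\ell\in F$. On a copy of $C$ on which $\Gamma$ acts through $\chi_a$, the function $y'=\delta^{-a}y$ is invariant under the first factor and has weight one for the second. It satisfies $x^p-x=d^ay'^\ell$. So the generic fiber of
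\[
A_r/\Gamma\longrightarrow J_{\chi_\infty}^r/\Gamma
\]
is a quotient of the kind considered in Lemma \ref{lem:Kummer}, with each $d_i$ a power of $d$. Applying the lemma over $F$, we find that $k(A_r/\Gamma)^{\perf}$ is the perfect closure of a purely transcendental extension of $k$. Hence $k(A_r/\Gamma)$ has a finite purely inseparable extension $F'$ which is purely transcendental over $k$.

The group $\Gamma$ acts faithfully on $A_r$. Therefore the generic fiber of $(A_r\times S)/\Gamma\to A_r/\Gamma$ is a Severi--Brauer variety of dimension $\ell-1$. Extending scalars to $F'$ does not change the perfect closure of its function field, and we conclude by Lemma \ref{lem:SB}.
\end{proof}

\subsection{The case of $\aalpha_p$}

\begin{theorem}\label{thm:alpha}
There is a smooth projective variety $X_1$, separably rationally connected up to Frobenius, on which $\aalpha_p$ acts freely.
\end{theorem}

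\begin{proof}
Since $J$ has $p$-rank zero, the $p$-th power map on $\Lie J$ is nilpotent. It is $p$-linear, so its kernel is a nonzero linear subspace, stable under $\muu_\ell$. Choose a $\muu_\ell$-stable line $\mathfrak a$ in this kernel. It is the Lie algebra of a $\muu_\ell$-stable subgroup scheme $\aalpha_{\mathfrak a}\subset J$.

Let $V_0\subset\Lie A_1$ be the sum of the copies of $\mathfrak a$ in the $\ell+1$ factors. Every stabilizer $\Gamma_s$ lies in the kernel of one of our characters, so it acts trivially on one of the factors. Thus $V_0^{\Gamma_s}\neq0$ for all $s\in S(k)$. By Lemma \ref{lem:flag}, some $V=V_0^{\oplus r}$ has an admissible flag.

The subgroup scheme $\aalpha_V\subset A_r$ acts freely on $Z=A_r\times S$ by translations. We apply Proposition \ref{prop:criterion} to the projection $Z\to S$. The resulting variety satisfies \eqref{eq:star} by Proposition \ref{prop:RC}.
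\end{proof}

\subsection{Unipotent group schemes via contracted products}

We now climb a central series. The obstruction to lifting a torsor through a central extension by $\aalpha_p$ need not vanish. It does vanish after $\aalpha_p$ is enlarged to $\aalpha_\E$ for a sufficiently positive bundle $\E$, and a contracted product then restores smoothness.

\begin{proposition}\label{prop:induction}
Let $G$ be a finite group scheme with a central subgroup scheme $\aalpha_p$, and let $G'=G/\aalpha_p$. Assume that $G'$ acts freely on a smooth projective variety $X'$. Then $G$ acts freely on a smooth projective variety $X$ which admits a finite universal homeomorphism
\[
X\longrightarrow X'\times(X_1/\aalpha_p)^n
\]
for some $n$.
\end{proposition}

\begin{proof}
Let $B=X'/G'$. By Serre vanishing, there is a very ample line bundle $L$ on $B$ with
\[
H^1(B,L^{\otimes p})=H^2(B,L)=0.
\]
A basis of $H^0(B,L)$ embeds $\O_B$ as a subbundle of a direct sum $\E$ of copies of $L$. This gives a closed immersion $\aalpha_p\times B\subset\aalpha_\E$. The sequence \eqref{eq:alpha} shows that $H^2_{\mathrm{fppf}}(B,\aalpha_\E)=0$.

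Pushing out the extension $G$ along $\aalpha_p\times B\subset\aalpha_\E$, we obtain a central extension of $B$-group schemes
\[
1\longrightarrow\aalpha_\E\longrightarrow\widetilde G\longrightarrow G'\times B\longrightarrow1,\qquad G\times B\subset\widetilde G.
\]
The obstruction to lifting a $G'$-torsor to a $\widetilde G$-torsor lies in $H^2_{\mathrm{fppf}}(B,\aalpha_\E)$, see \cite[\S IV.4.2]{Giraud}. So there is a $\widetilde G$-torsor $P\to B$ with $P/\aalpha_\E\cong X'$ as $G'$-torsors.

Since $\E$ is globally generated, there is an exact sequence of vector bundles
\[
0\longrightarrow\mathcal K\longrightarrow\O_B^{\oplus n}\longrightarrow\E\longrightarrow0.
\]
The group scheme $\aalpha_p^n$ acts freely on $X_1^n$. By Lemma \ref{lem:quotient}, the scheme
\[
T=(X_1^n\times B)/\aalpha_{\mathcal K}
\]
is smooth and projective over $B$. It is an $\aalpha_\E$-torsor over $(X_1/\aalpha_p)^n\times B$. We define
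\[
X=P\times_B^{\aalpha_\E}T.
\]
This contracted product is smooth over $P/\aalpha_\E=X'$, hence over $k$. It is an $\aalpha_\E$-torsor over
\[
(P/\aalpha_\E)\times_B(T/\aalpha_\E)=X'\times(X_1/\aalpha_p)^n.
\]
This gives the required finite universal homeomorphism, and shows that $X$ is connected and projective.

As $\aalpha_\E$ is central in $\widetilde G$, the action of $G\subset\widetilde G$ on $P$ induces an action on $X$. The projection $X\to X'$ is equivariant for $G\to G'$, so every stabilizer is contained in $\aalpha_p$. But $\aalpha_p$ acts through the above $\aalpha_\E$-torsor structure, hence freely. Therefore $G$ acts freely on $X$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:A}]
We prove $(1)\Rightarrow(2)$ by induction on the order of $G$, taking a point for the trivial group. A nontrivial infinitesimal unipotent group scheme over $k$ contains a central copy of $\aalpha_p$, see \cite[IV, \S2]{DG}. Apply Proposition \ref{prop:induction} to the variety $X'$ given by the induction hypothesis. Property \eqref{eq:star} is invariant under finite universal homeomorphisms of varieties, and stable under products by Lemma \ref{lem:frobenius}. It holds for $X'$ and $X_1$, so it holds for $X$.

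The implication $(2)\Rightarrow(3)$ follows from Lemma \ref{lem:frobenius}.

For $(3)\Rightarrow(1)$, suppose that $G$ is not connected. Then $G_{\mathrm{red}}$ is a nontrivial constant $p$-group, so $\mathbb Z/p\mathbb Z$ acts freely on a smooth projective rationally chain connected variety. The quotient is again smooth, projective and rationally chain connected. This is impossible, since the \'etale fundamental group of such a variety is finite of order prime to $p$, see \cite{CL}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:B}]
Take $X=X_1^r$ and $Y=X/\aalpha_p^r$. Both are smooth, projective and rationally connected, and (1) holds because the action is free. Locally on $Y$, the torsor $X\to Y$ is given by equations $z_i^p=f_i$ for $1\leq i\leq r$, where each $f_i$ is well defined up to adding a $p$-th power. So the $df_i$ glue to global one-forms on $Y$. Since $X$ is smooth, they are everywhere linearly independent by the Jacobian criterion.
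\end{proof}

\section{Twisted forms and examples of small dimension}\label{sec:applications}

\subsection{Forms without rational points}

\begin{proposition}\label{prop:index}
Let $G=\aalpha_{p^m}$ act freely on a projective variety $X$. Let $P$ be the $G$-torsor $z^{p^m}=1/t$ over $k((t))$, and let $Y=P\times^GX$. Then the degree of every closed point of $Y$ is divisible by $p^m$.
\end{proposition}

\begin{proof}
Let $K'$ be a finite extension of $k((t))$ with $Y(K')\neq\emptyset$. Let $\O'$ be its valuation ring and $v$ its normalized valuation. As $k$ is algebraically closed, we have $v(t)=[K':k((t))]$.

A $K'$-point of $Y$ is a morphism $P_{K'}\to X$ which is equivariant up to the inversion of $G$. Hence, up to sign, the class of $P_{K'}$ is the pullback of the torsor $X\to X/G$ along a $K'$-point of $X/G$. This point extends to $\O'$, since $X/G$ is proper. So the class of $P_{K'}$ lies in the image of
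\[
H^1_{\mathrm{fppf}}(\O',G)=\O'/\O'^{\,p^m}\longrightarrow K'/K'^{\,p^m}=H^1_{\mathrm{fppf}}(K',G).
\]
In other words, $1/t=a+b^{p^m}$ with $a\in\O'$ and $b\in K'$. Since $v(1/t)<0$, we obtain $v(t)=-p^mv(b)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:C}]
If $K$ is the function field of a curve, let $t\in K$ be a uniformizer at a closed point, so that $K\subset k((t))$. Let $X$ be given by Theorem \ref{thm:A}(2) for $G=\aalpha_{p^m}$. Let $Y$ be its twist by the torsor $z^{p^m}=1/t$ over $K$.

This torsor becomes trivial over $K^{1/p^m}$, where $Y$ becomes isomorphic to the base change of $X$. So $Y$ is smooth, projective and geometrically integral, and (1) holds. Since $[K^{1/p^m}:K]=p^m$, the index of $Y$ divides $p^m$. A closed point of $Y$ gives a zero-cycle of the same degree over $k((t))$. By Proposition \ref{prop:index}, this degree is divisible by $p^m$, which proves (2).
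\end{proof}

\begin{remark}\label{rem:sharp}
The theorem of \cite{dJS} says that a smooth projective, geometrically separably rationally connected variety over $k(t)$ has a rational point. By Proposition \ref{prop:index}, it follows that $\aalpha_p$ never acts freely on a smooth projective separably rationally connected variety.
\end{remark}

\subsection{A threefold and a fourfold}

In this subsection $p\geq3$, so that $\ell=2$, and $E$ is a supersingular elliptic curve. The curve $C$ is a quotient of the curve $x^p-x=y^{p+1}$, which is isomorphic to the Fermat curve of degree $p+1$. The latter is supersingular \cite{SK}. Hence $J$ is isogenous to a power of $E$, and there is a surjective homomorphism $J\to E$. The nontrivial element of $\muu_2$ is the hyperelliptic involution of $C$. So this homomorphism is $\muu_2$-equivariant for the action of $\pm1$ on $E$.

\begin{example}\label{ex:fourfold}
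Let $\Gamma$ act on $E^3$ by signs, through its three nontrivial characters. Then $V=\Lie E^3$ is isomorphic to the representation of Example \ref{ex:Klein}, and $\aalpha_V$ is the Frobenius kernel of $E^3$. Proposition \ref{prop:criterion} applies to
\[
Z=E^3\times\P^1\longrightarrow\P^1.
\]
It gives a smooth projective fourfold with a free action of $\aalpha_p$. There is an equivariant surjection $A_1\to E^3$, so this fourfold is dominated by $(A_1\times\P^1)/\Gamma$. It is therefore rationally connected by Proposition \ref{prop:RC}.
\end{example}

One can save a dimension by letting the abelian variety itself map to $\P^1$.

\begin{example}\label{ex:threefold}
Let $\tau,\tau'$ be a basis of $E[2]$. We let the three involutions of $\Gamma$ act on $Z=E^3$ by
\begin{align*}
\gamma_1(z_1,z_2,z_3)&=(z_1+\tau,\,-z_2,\,-z_3),\\
\gamma_2(z_1,z_2,z_3)&=(\tau'-z_1,\,z_2,\,-z_3),\\
\gamma_3(z_1,z_2,z_3)&=(\tau+\tau'-z_1,\,-z_2,\,z_3).
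\end{align*}
The induced representation on $V=\Lie E^3$ is again the sum of the three nontrivial characters. Consider the morphism
\[
Z\xrightarrow{\ \mathrm{pr}_1\ }E\xrightarrow{\ F\ }E^{(p)}\longrightarrow E^{(p)}/\{\pm1\}\cong\P^1.
\]
It is $\aalpha_V$-invariant. It is $\Gamma$-equivariant for the faithful action of $\Gamma\cong E^{(p)}[2]$ on $\P^1$ induced by translations. All faithful actions of the Klein four-group on $\P^1$ are conjugate, so we may identify the target with $S$. Proposition \ref{prop:criterion} gives a smooth projective threefold $X$ with a free action of $\aalpha_p$, and a dominant $\Gamma$-invariant rational map $\varphi\colon E^3\dashrightarrow X$.

The Kummer surface $E^2/\{\pm1\}$ is dominated by $J^2/\muu_2$, so it is unirational by Lemma \ref{lem:Kummer}. The quotient of $E\times\{z_2\}\times E$ by $\gamma_2$ and the quotient of $E\times E\times\{z_3\}$ by $\gamma_3$ are both isomorphic to it. Let $(z_1,z_2,z_3)$ and $(z_1',z_2',z_3')$ be general points of $E^3$, and let $w\in E$ be general. Then any two consecutive points among
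\[
\varphi(z_1,z_2,z_3),\qquad\varphi(w,z_2,z_3'),\qquad\varphi(z_1',z_2',z_3')
\]
are the images of two general points of one of these unirational surfaces. They are therefore joined by a rational curve in $X$. Hence $X$ is rationally chain connected.
\end{example}

\begin{proof}[Proof of Proposition \ref{prop:D}]
Statements (1) and (2) are Examples \ref{ex:threefold} and \ref{ex:fourfold}.

For the first assertion, let $p$ be arbitrary, and let $X$ be smooth, projective and rationally chain connected of dimension at most two. Its Albanese variety is trivial, so its odd Betti numbers vanish. The degree of its top Chern class is its $\ell$-adic Euler characteristic, which is therefore positive. So every vector field on $X$ has a zero.
\end{proof}

\end{document}
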